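\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}

\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\tr}{tr}
\newcommand{\exl}{\ex^{\mathrm{lin}}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\title{Bipartite graphs whose Berge, Tur\'an and Zarankiewicz exponents differ}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we show that the exponent in a bipartite Tur\'an problem can drop when graphs are replaced by hypergraphs. For every $\eps>0$ we construct a bipartite graph $F$ with $\ex(n,F)=\Omega(n^{4/3})$ such that every Berge-$F$-free hypergraph of large enough uniformity has $O(n^{5/4+\eps})$ hyperedges. For linear hypergraphs the drop occurs in every uniformity at least three. This answers questions of Gr\'osz, Methuku and Tompkins and of Verstra\"ete. With the same building blocks we construct a bipartite graph whose Zarankiewicz number exceeds its Tur\'an number by a power of $n$, which disproves a conjecture of Erd\H{o}s and Simonovits.
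\end{abstract}

\section{Introduction}

For a graph $F$, let $\ex(n,F)$ be the largest number of edges in an $F$-free graph on $n$ vertices. When $F$ is bipartite the main problem is to find the exponent of $n$ in this function, and this has been done in rather few cases (see the survey \cite{FS}). We are interested in whether the exponent survives two standard changes to the problem.

The first change is to pass to hypergraphs. Following Gerbner and Palmer \cite{GP}, a hypergraph contains a {\em Berge-$F$} if a copy of $F$ can be placed on its vertices so that the edges of the copy lie in distinct hyperedges. We write $\ex_r(n,F^B)$ for the largest number of hyperedges in an $r$-uniform hypergraph on $n$ vertices with no Berge-$F$. We write $\exl_r(n,F^B)$ for the same maximum over {\em linear} hypergraphs, those in which two hyperedges share at most one vertex. Choosing one pair from each hyperedge shows that $\exl_r(n,F^B)\le\ex(n,F)$, and also $\ex_r(n,F^B)\le \ex(n,F)$ once $r\ge |V(F)|$ \cite{GP}.

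Let $\Theta_{k,t}$ consist of $t$ internally disjoint paths of length $k$ with the same ends. Faudree and Simonovits \cite{FaS} and Conlon \cite{Conlon} proved that $\ex(n,\Theta_{k,t})=\Theta(n^{1+1/k})$ for large $t$. He and Tait showed that this exponent persists in hypergraphs, provided that $t$ may grow with the uniformity.

\begin{theorem}[He and Tait \cite{HT}]\label{HT}
For all $r,k\ge2$ there is a $t$ such that $\ex_r(n,\Theta_{k,t}^B)=\Theta(n^{1+1/k})$.
\end{theorem}

They asked how the answer depends on $r$. Gr\'osz, Methuku and Tompkins \cite{GMT} posed the problem in general: is there a bipartite graph $F$ containing a cycle such that $\ex_r(n,F^B)=o(\ex(n,F))$ for all large $r$? Verstra\"ete had asked the same question for linear hypergraphs (see \cite{GMT,Timmons}). Our first main result answers both questions, with a polynomial gap.

\begin{theorem}\label{berge}
For every $\eps>0$ there are a connected bipartite graph $F$ and an integer $r_0$ such that $\ex(n,F)=\Omega(n^{4/3})$, while
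\[
\exl_r(n,F^B)=O(n^{5/4+\eps})\ \text{ for } r\ge3,
\qquad
\ex_r(n,F^B)=O(n^{5/4+\eps})\ \text{ for } r\ge r_0 .
\]
For every fixed $r$, both of these functions are $\Omega(n^{5/4-\eps})$.
\end{theorem}

The second change is to prescribe which side of $F$ goes where. A {\em signed graph} is a bipartite graph with an ordered pair of parts, whose members we call {\em points} and {\em lines}. A {\em signed copy} of one signed graph in another sends points to points and lines to lines. The {\em Zarankiewicz number} $z(n,F)$ is the largest number of edges in a signed graph with $n$ points, $n$ lines and no signed copy of $F$. It is easy to see that $\ex(n,F)=O(z(n,F))$. Erd\H{o}s and Simonovits conjectured that conversely $z(n,F)=O(\ex(n,F))$ (see \cite{FS,DGL}). Our second main result shows that this is false.

\begin{theorem}\label{zar}
There are a connected signed graph $F$ and a constant $\eps>0$ such that
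\[
z(n,F)=\Omega(n^{4/3})\qquad\text{and}\qquad \ex(n,F)=O(n^{4/3-\eps}).
\]
\end{theorem}

Both graphs are assembled from long chains of overlapping copies of $\Theta_{4,4}$. Such chains can stand in for edges. In a graph with $n^{5/4+\eps}$ edges, almost every edge can be bypassed by them. In the symplectic generalized quadrangle, only adjacent vertices can be joined in this way. Thus a small configuration which the quadrangle avoids can be turned into a sparse graph which it still avoids.

The closest earlier construction that we know of is the counterexample to the compactness conjecture in \cite{OpenAI}. It forbids a finite family of graphs, and it already exploits the different behaviour of subdivided complete bipartite graphs in symplectic quadrangles of even and odd order. Here only one graph is forbidden, so the upper bounds must also cover hosts with many short cycles. The sources of our other tools are given where they are used.

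Section \ref{prelim} introduces the chains, and Section \ref{proofberge} proves Theorem \ref{berge}. Sections \ref{prelimzar} and \ref{proofzar} are devoted to Theorem \ref{zar}.

\section{Preliminaries}\label{prelim}

To {\em join} two disjoint sets of points $P$ and $P'$ is to add, for each $x\in P$ and $y\in P'$, a new line adjacent to exactly $x$ and $y$. Fix an integer $s\ge1$. We use three signed graphs.
\begin{itemize}
\item The {\em necklace} $N_{2k}$, for $k\ge2$, is obtained from $2k$ disjoint pairs of points in cyclic order by joining each pair to the next.
\item A {\em link} with {\em roots} $c$ and $a$ is obtained from disjoint sets of points $\{c\},P_1,\dots,P_{2s},\{a\}$, where $|P_i|=2$, by joining each set to the next.
\item A {\em hook} with {\em roots} $c$ and $\ell$ is a link with roots $c$ and $a$, together with a new line $\ell$ adjacent only to $a$.
\end{itemize}
Note that $N_{2s+2}$ contains a link together with a further line adjacent to both of its roots. In particular it contains a hook whose roots are adjacent in the necklace.

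Let $\omega$ be a nondegenerate alternating bilinear form on $\mathbb{F}_q^4$. The points of the signed graph $W(q)$ are the $1$-dimensional subspaces, its lines are the $2$-dimensional subspaces $\ell$ with $\ell^\perp=\ell$, and adjacency is containment. This graph is $(q+1)$-regular, has $(q+1)(q^2+1)$ vertices in each part, and has girth $8$. When $q$ is even it has an automorphism exchanging points and lines (see \cite[Chapter 3]{PT}).

\begin{lemma}\label{forcing}
The following hold for signed copies in $W(q)$.
\begin{enumerate}
\item[(a)] The roots of a link are orthogonal.
\item[(b)] If two hooks have the same roots $c,\ell$ and are otherwise disjoint, then $c$ is adjacent to $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Points on a common line are orthogonal. Let $L_i$ be the $2$-dimensional space spanned by $P_i$. Then $L_{i+1}\subseteq L_i^\perp$, and equality holds by dimension. Hence $L_{2s}=L_1^\perp$. Since $c\subset L_1^\perp$ and $a\subset L_{2s}^\perp$, this proves (a). In (b), the point $c$ is orthogonal to two distinct points of $\ell$ by (a), so $c\subset\ell^\perp=\ell$.
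\end{proof}

We next show that necklaces are easy to find. The following lemma is a version of an inequality of Janzer \cite{Janzer}, with walks weighted as by Kim, Lee, Liu and Tran \cite{KLLT}. We include the proof because we need labels on edges as well as on vertices.

Let $\Gamma$ be a nonempty loopless multigraph with positive edge weights $w(f)$ and no isolated vertices. Write $\deg x$ for the total weight of the edges at $x$. A walk $x_0,f_1,x_1,\dots,f_j,x_j$ has {\em weight}
\[
\prod_{i=1}^j \frac{w(f_i)}{\sqrt{\deg x_{i-1}\deg x_i}}.
\]
Let $M(x,y)$ be the total weight of the walks of length one from $x$ to $y$. Then $M$ is symmetric and $M^j$ counts walks of length $j$ by weight. The vector $(\sqrt{\deg x})_x$ is an eigenvector with eigenvalue $1$. So if $\Gamma$ has at most $N$ vertices, H\"older's inequality gives
\begin{equation}\label{holder}
\tr M^{2k-2}\le N^{1/k}(\tr M^{2k})^{1-1/k}\le N^{1/k}\tr M^{2k}.
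\end{equation}
A {\em random closed walk} of a given length is chosen with probability proportional to its weight. Given two opposite vertices of such a walk, the two halves between them are independent and identically distributed.

Suppose that every vertex and edge of $\Gamma$ has a {\em label} $\Lambda(\cdot)$, a set of size at most $4$. A walk is {\em proper} if the labels along it are pairwise disjoint, where the initial vertex of a closed walk is counted once.

\begin{lemma}\label{walks}
Let $k\ge2$. Suppose that for every vertex $x$ and every element $z$, the edges $f=xy$ with $z\in\Lambda(f)\cup\Lambda(y)$ have total weight at most $\beta\deg x$. Then a random closed walk of length $2k$ is improper with probability at most $4k\sqrt{10k\beta N^{1/k}}$.
\end{lemma}

\begin{proof}
An improper closed walk has one of its $4k$ rotations and reflections in the following event $E$: the set $\Lambda(x_0)\cup\Lambda(f_1)$ meets a label on the subwalk $x_1,f_2,\dots,x_{k+1}$. For an edge $f$ directed from $x_0$ to $x_1$, let $b(f,y)$ be the total weight of the walks of length $k$ from $x_1$ to $y$ with a label meeting $\Lambda(x_0)\cup\Lambda(f)$. The total weight of $E$ is
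\[
\sum_{f,y}\frac{w(f)}{\sqrt{\deg x_0\deg x_1}}\,b(f,y)\,M^{k-1}(y,x_0).
\]
By the Cauchy--Schwarz inequality its square is at most
\[
\Big(\sum_{f,y}\frac{w(f)}{\deg x_0}M^{k-1}(y,x_0)^2\Big)
\Big(\sum_{f,y}\frac{w(f)}{\deg x_1}b(f,y)^2\Big).
\]
The first factor is $\tr M^{2k-2}$. The labels on a walk of length $k$ have at most $4(2k+1)\le10k$ elements in total, so for fixed $x_1$ and $y$,
\[
\sum_f\frac{w(f)}{\deg x_1}\,b(f,y)\le10k\beta\, M^k(x_1,y).
\]
Since $b(f,y)\le M^k(x_1,y)$, the second factor is at most $10k\beta\tr M^{2k}$. The closed walks have total weight $\tr M^{2k}$, so the result follows from \eqref{holder}.
\end{proof}

\begin{lemma}\label{necklace}
For $k\ge2$, a signed graph on $n$ vertices with no signed copy of $N_{2k}$ has $O_k(n^{5/4+4/k})$ edges.
\end{lemma}

\begin{proof}
It is enough to find a necklace in a signed graph $G$ with at most $n$ vertices and minimum degree $\delta\ge Cn^{1/4+4/k}$, where $C=C(k)$ is large. Apply Lemma \ref{walks} to $G$ with unit weights, $\Lambda(x)=\{x\}$, empty edge labels and $\beta=1/\delta$. A random closed walk $x_0x_1\dots x_7$ repeats a vertex with probability at most
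\[
\eta:=16\sqrt{40/C}\;n^{-2/k}\le 1/100 .
\]
By rotation this remains true conditioned on $x_0$ being a point. We work with this conditional distribution.

For $i\ne0,4$, let $p_i$ be the conditional probability of the observed value of $x_i$ given the observed values of $x_0$ and $x_4$. Since $x_i$ and $x_{8-i}$ are conditionally independent and identically distributed, $\mathbb{E}[p_i]=\mathbb{P}[x_i=x_{8-i}]\le\eta$. Thus $\mathbb{P}[p_i>100\eta]\le1/100$. The same holds for the six quantities defined with $(x_2,x_6)$ in place of $(x_0,x_4)$. Call the walk {\em good} if its vertices are distinct and all twelve quantities are at most $100\eta$. It is good with probability at least $0.87$.

Define a bipartite multigraph whose two sides are copies of the set of ordered pairs of points. Each good walk gives an edge from $(x_0,x_4)$ on the left to $(x_2,x_6)$ on the right. The weight of this edge is the probability of the walk, and its label is $\{x_1,x_3,x_5,x_7\}$. A vertex is labelled by its two points. For a left vertex $P$ let $\pi(P)=\mathbb{P}[(x_0,x_4)=P]$, and define $\pi$ on the right similarly, so that $\sum_P\pi(P)=2$. Repeatedly delete any vertex $P$ whose current degree is at most $\pi(P)/4$. This removes weight at most $1/2$, and so leaves a nonempty multigraph $\Gamma$.

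For a vertex $P$ of $\Gamma$ and a vertex $z$ of $G$, the good walks at $P$ with $z$ in one of the other six positions have weight at most $600\eta\,\pi(P)\le2400\eta\deg P$. So Lemma \ref{walks} applies with $\beta=2400\eta$ and $N=2n^2$. For large $C$ its bound is less than $1$. A proper closed walk of length $2k$ in $\Gamma$ is a signed copy of $N_{2k}$ in $G$.
\end{proof}

Two points of a signed graph are {\em $T$-linked} if, for every set $Z$ of at most $T$ vertices, they are the roots of a signed copy of the link whose other vertices avoid $Z$. This relation is symmetric. We define {\em $T$-hooked} pairs, consisting of a point and a line, in the same way.

\begin{lemma}\label{hooked}
In a signed graph on $n$ vertices, all but $O_{s,T}(n^{5/4+4/(s+1)})$ edges are $T$-hooked.
\end{lemma}

\begin{proof}
For each edge $e$ which is not $T$-hooked, fix a set $Z_e$ of at most $T$ vertices, disjoint from $e$, which meets every hook rooted at $e$. Choose a uniformly random set $U$ of vertices, and keep those $e$ with $e\subseteq U$ and $Z_e\cap U=\varnothing$. For some $U$ we keep at least a $2^{-T-2}$ proportion of these edges. The kept edges contain no signed $N_{2s+2}$, since it would give a hook inside $U$ rooted at a kept edge. Now apply Lemma \ref{necklace}.
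\end{proof}

\section{Proof of Theorem \ref{berge}}\label{proofberge}

Let $s$ be large in terms of $\eps$. To define $F$, start with a link with roots $a$ and $a'$. Add a line $\ell$ adjacent to $a$, a line $\ell'$ adjacent to $a'$, and a point $c$. Finally add two hooks with roots $c,\ell$ and two hooks with roots $c,\ell'$, using new vertices for everything except the roots. The result is a connected signed graph with $60s+9$ vertices and $80s+6$ edges.

\begin{claim}
$\ex(n,F)=\Omega(n^{4/3})$.
\end{claim}

\begin{proof}
Suppose that $W(q)$ contains a signed copy of $F$. By Lemma \ref{forcing}, the point $c$ lies on both $\ell$ and $\ell'$, and $a'$ is orthogonal to $a$. Also $a'$ is orthogonal to $c$, since both lie on $\ell'$. As $a$ and $c$ span $\ell$, we get $a'\subset\ell^\perp=\ell$. Then $\ell$ and $\ell'$ share the two points $c$ and $a'$, a contradiction.

For even $q$ the automorphism exchanging points and lines shows that $W(q)$ contains no copy of $F$ at all. Take the largest power $q$ of $2$ for which $W(q)$ has at most $n$ vertices.
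\end{proof}

In a hypergraph we can let the vertex $c$ act both as a point and as a line.

\begin{claim}\label{linear}
$\exl_r(n,F^B)=O(n^{5/4+4/(s+1)})$ for every $r\ge3$.
\end{claim}

\begin{proof}
Keep three vertices of each hyperedge and pass to a $3$-partite subhypergraph, losing a constant factor. It is then enough to find a Berge-$F$ in a linear $3$-partite $3$-uniform hypergraph with parts $V_1,V_2,V_3$ and $Cn^{5/4+4/(s+1)}$ hyperedges, where $C$ is large.

Let $G$ be the signed graph with points $V_1$ and lines $V_2$ formed by the pairs which lie in a hyperedge. By linearity its edges correspond bijectively to the hyperedges. Put $T=3|E(F)|$. By Lemma \ref{hooked}, at least half of the hyperedges correspond to $T$-hooked edges of $G$. These hyperedges similarly define a signed graph $G'$ with points $V_3$ and lines $V_1$.

By Lemma \ref{necklace}, $G'$ contains a link with roots $a,a'\in V_3$ and a further vertex $c\in V_1$ adjacent to both. Let $\{c,\ell,a\}$ and $\{c,\ell',a'\}$ be the hyperedges containing $ca$ and $ca'$. By linearity $\ell\ne\ell'$, and neither vertex is in the link, as both are in $V_2$. Use these two hyperedges for the edges $\ell a$ and $\ell'a'$ of $F$, and use the corresponding hyperedges for the edges of the link. All of these hyperedges are distinct.

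The edges $c\ell$ and $c\ell'$ are $T$-hooked in $G$. So we can choose the four hooks in $G$ one at a time, with the non-root vertices of each avoiding all hyperedges used before it. Every edge of a hook has an end which is not a root, so its hyperedge has not been used before. This gives a Berge-$F$.
\end{proof}

Now let $r_0$ be the Ramsey number $R(F,K_3)$, and let $H$ be a Berge-$F$-free $r$-uniform hypergraph with $r\ge r_0$. We reduce to the linear case with a Ramsey argument like the one in \cite{GMT}. Call a pair {\em light} if it lies in fewer than $|E(F)|$ hyperedges. The other pairs form an $F$-free graph, since otherwise distinct hyperedges could be chosen greedily. So we may choose in every hyperedge a triple whose three pairs are light. Each such triple shares a pair with fewer than $3|E(F)|$ hyperedges. Greedily we find at least $|E(H)|/(3|E(F)|)$ of the triples which form a linear hypergraph. It has no Berge-$F$, and so Claim \ref{linear} gives $|E(H)|=O(n^{5/4+4/(s+1)})$.

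For the last statement of the theorem, take a binomial random $r$-uniform hypergraph with $m$ expected hyperedges. The expected number of pairs of hyperedges sharing two vertices is $O(m^2/n^2)$, and the expected number of Berge copies of $F$ is $O(n^{60s+9}(m/n^2)^{80s+6})$. Let $m$ be a small constant times $n^{2-(60s+7)/(80s+5)}$. Deleting one hyperedge from each of these configurations leaves at least $m/2$ hyperedges in expectation. The exponent tends to $5/4$ as $s\to\infty$. This completes the proof of Theorem \ref{berge}.

\section{Preliminaries for Theorem \ref{zar}}\label{prelimzar}

Let $K_{3,3}'$ be obtained from $K_{3,3}$ by replacing every edge with a path of length two. In this section $G$ runs through a sequence of bipartite graphs, $d\to\infty$ along the sequence, and
\begin{equation}\label{host}
\begin{gathered}
\text{$G$ is $K_{3,3}'$-free, both parts of $G$ have size $d^{3+o(1)}$,}\\
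\text{and all degrees in $G$ are $d^{1+o(1)}$.}
\end{gathered}
\end{equation}
Our goal is a large and well spread family of $8$-cycles in $G$. We pass to subsequences freely.

We first set up a way to keep track of exponents. Let $I$ be a fixed finite set of coordinates, and for each $G$ let $X\subseteq V(G)^I$ be nonempty. For $S\subseteq I$ let $X_S$ be the projection of $X$ to $S$. We call $X$ {\em regular}, with {\em dimension function} $h$, if the following hold:
\begin{itemize}
\item for every $S$ we have $|X_S|=d^{h(S)+o(1)}$, and every member of $X_S$ extends to $d^{h(I)-h(S)+o(1)}$ members of $X$, with a uniform error term;
\item any two coordinates are equal either in all members of $X$ or in none.
\end{itemize}
Projections of regular families are regular. Write $h(S'\mid S)=h(S'\cup S)-h(S)$. The number $h(S)$ is the limit of the Shannon entropy, to base $d$, of the $S$-coordinates of a uniformly random member of $X$. So $h$ obeys the usual rules: it is monotone, the chain rule holds, and further conditioning does not increase it. If $h(x\mid y)>0$, then the coordinates $x$ and $y$ always differ.

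Parts (a) and (c) of the next lemma are forms of the uniformization in \cite{ANSTV} and of the copying argument of Zhang and Yeung \cite{ZY}.

\begin{lemma}\label{regular}
\begin{enumerate}
\item[(a)] Every nonempty family $X$ has a regular subfamily of size $d^{-o(1)}|X|$.
\item[(b)] Let $X'\subseteq X$ be regular with dimension functions $h'$ and $h$. Then $h'(S)\le h(S)$ and $h'(I\mid S)\le h(I\mid S)$ for every $S$. In particular, if $h'(I)=h(I)$ then $h'=h$.
\item[(c)] Let $X$ be regular, let $S\subseteq I$ and fix $j$. There is a regular family of $j$-tuples of members of $X$ which agree on $S$, in which each of the $j$ members has dimension function $h$ and the total dimension is $h(S)+j\,h(I\mid S)$.
\item[(d)] Let $X$ be regular, and suppose that $h(v\mid S)>0$ for every $v\in S'$. Then every member of $X_S$ has an extension whose $S'$-coordinates avoid any given set of bounded size.
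\end{enumerate}
\end{lemma}

\begin{proof}
For (a), classify the members of $X$ by which of their coordinates are equal and, for each $S$, by the dyadic interval $[D_S,2D_S)$ containing the number of members which agree with them on $S$. There are at most $L=(\log d)^{O(1)}$ classes. Take the largest. Its projection to $S$ has size at most $|X|/D_S$. Repeatedly delete all extensions of any $S$-tuple which has fewer than $D_S/(2^{|I|+1}L)$ extensions left. At most $|X|/(2L)$ members are deleted, and the rest form a regular family along a subsequence.

Part (b) is immediate. For (c), apply (a) to the family of all $j$-tuples which agree on $S$. For any $S'\subseteq I$, fixing the $S'$-coordinates of one of the $j$ members leaves at most a $d^{-h(S')+o(1)}$ proportion of this family. So the dimension of these coordinates does not drop in the regular subfamily. For (d), at most a $d^{-h(v\mid S)+o(1)}$ proportion of the extensions have a given value at $v$.
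\end{proof}

We refer to (c) as taking {\em independent copies over $S$}. As with entropy, the formula for the total dimension implies that dimensions conditioned on $S$ add across different copies. By (d) and \eqref{host}, a regular family contains neither of the following.
\begin{itemize}
\item[(K1)] Six distinct vertices, every two $x,z$ of which have a common neighbour $y$ with $h(y\mid x,z)>0$.
\item[(K2)] Three walks $a\ell_iu_i$, with $u_1,u_2,u_3$ distinct and $\ell_1,\ell_2,\ell_3$ distinct, such that $h(v\mid u_1,u_2,u_3)>0$ for each $v\in\{a,\ell_1,\ell_2,\ell_3\}$.
\end{itemize}
Indeed, in (K1) we could greedily choose nine common neighbours to form a $K_{3,3}'$. In (K2) we could fix $u_1,u_2,u_3$ and greedily choose three disjoint extensions.

The next lemma is the key inequality. The device of lengthening a short leg in its proof comes from the work of Conlon, Janzer and Lee \cite{CJL} on subdivisions.

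\begin{lemma}\label{key}
Consider a regular family of walks $a\ell umb$ in which $h(\ell\mid a,b)$, $h(u\mid a,b)$ and $h(m\mid a,b)$ are positive. There are three independent copies $a\ell_iu_im_ib$ over $\{a,b\}$ such that
\[
h(a,b)+3h(u\mid a,b)=h(u_1,u_2,u_3)\le3h(u).
\]
\end{lemma}

\begin{proof}
Take a large fixed number of independent copies over $\{a,b\}$. The $\ell_i$ are distinct, as are the $u_i$ and the $m_i$. By (K1) and Ramsey's theorem there are three indices, say $1,2,3$, any two of which satisfy
\begin{equation}\label{lightlines}
h(a\mid\ell_i,\ell_j)=h(b\mid m_i,m_j)=0.
\end{equation}
Put $U=\{u_1,u_2,u_3\}$. It suffices to show that $h(a,b\mid U)=0$, and by symmetry that $h(a\mid U)=0$.

Suppose that $h(a\mid U)>0$. By (K2) we may assume that $h(\ell_1\mid U)=0$. With $S=\{\ell_1,u_2,u_3\}$, this gives
\[
h(a\mid S)\ge h(a\mid U,\ell_1)=h(a\mid U)>0 .
\]
By \eqref{lightlines}, also $h(\ell_i\mid S)\ge h(a\mid S)>0$ for $i=2,3$. Take two independent copies over $S$, and write $a'$ for the second copy of $a$. The members of $U'=\{a',u_2,u_3\}$ are distinct, since $h(a'\mid S)>0$. For $v\in\{a,\ell_2,\ell_3\}$ we have $h(v\mid U')\ge h(v\mid S,a')=h(v\mid S)>0$. Moreover
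\[
h(\ell_1\mid U')=h(\ell_1\mid a,u_2,u_3)\ge h(\ell_1\mid a,b,u_2,u_3)=h(\ell\mid a,b)>0.
\]
So the walks $a\ell_1a'$, $a\ell_2u_2$ and $a\ell_3u_3$ form (K2), a contradiction.
\end{proof}

A regular family of walks of length $j$ has dimension at most $3+j$. We call it {\em full} if equality holds. Each step adds at most $1$ to the dimension, so the subwalks of a full family are full.

\begin{lemma}\label{full}
In a full family of walks $a\ell umb$ we have $h(a,b)=6$, $h(u\mid a,b)=1$, $h(\ell\mid a,b)\ge2/3$ and $h(m\mid a,b)\ge2/3$.
\end{lemma}

\begin{proof}
First, a full family of walks $xyz$ has $h(y\mid x,z)=0$. Otherwise the neighbourhood of a fixed $y$, which has size $d^{1+o(1)}$, contains $d^{2-o(1)}$ pairs with at least nine common neighbours. By the K\H{o}v\'ari--S\'os--Tur\'an theorem \cite{KST} these pairs contain a $K_{3,3}$, which gives a $K_{3,3}'$ in $G$.

Next we show that $\tau:=h(u\mid\ell,b)\le1/3$. Assume that $\tau>0$. By the first paragraph $h(u\mid\ell,m)=h(m\mid u,b)=0$. Thus $h(m\mid\ell,b)\ge\tau$, $h(u,b)=5$ and $h(\ell\mid u,b)=1$. Take six independent copies of $\ell umb$ over $\{\ell,b\}$. By (K1), two of them, say $\ell umb$ and $\ell u'm'b$, satisfy $h(\ell\mid u,u')=0$. The walks $u'\ell umb$ have
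\[
h(\ell\mid u',b)=1,\qquad h(u\mid u',b)=h(\ell,u\mid u',b)=1+\tau,\qquad h(m\mid u',b)\ge\tau .
\]
Lemma \ref{key} gives $5+3(1+\tau)\le9$, as required.

Finally put $\lambda=h(u\mid a,b)$. By the first paragraph $h(a,u,b)=7$, so $\lambda=7-h(a,b)\ge1$. Hence $h(\ell\mid a,b)\ge\lambda-\tau\ge2/3$, and by symmetry $h(m\mid a,b)\ge2/3$. Now Lemma \ref{key} gives $7+2\lambda\le9$, so $\lambda=1$.
\end{proof}

\begin{lemma}\label{cycles}
There is a regular family of $8$-cycles $a\ell_1u_1m_1bm_2u_2\ell_2$ of dimension $8$, with $a$ in a prescribed part of $G$, such that the following holds for both $S=\{a,b\}$ and $S=\{u_1,u_2\}$. We have $h(S)=6$, the other two vertices $v$ in the same part as $S$ have $h(v\mid S)=1$, and the remaining four have $h(v\mid S)\ge2/3$.
\end{lemma}

\begin{proof}
Lemma \ref{regular}(a) gives a full family of walks $a\ell umb$ starting in the prescribed part. By Lemma \ref{full}, the three copies in Lemma \ref{key} have $h(u_1,u_2,u_3)=9$, and so $h(u_1,u_2)=6$. Keep the first two copies. They have total dimension $8=h(a,b,u_1,u_2)$. By submodularity,
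\[
h(a,u_1,u_2)+h(b,u_1,u_2)\ge h(a,b,u_1,u_2)+h(u_1,u_2)=14 .
\]
Each term on the left is at most $7$, so the walks $u_1\ell_1a\ell_2u_2$ and $u_1m_1bm_2u_2$ are also full. Lemma \ref{full} now gives all the stated dimensions. Any two of the eight coordinates in the same part lie on a full walk or are opposite on the cycle. In the first case they differ by fullness, and opposite coordinates such as $\ell_1,m_2$ differ by independence over $\{a,b\}$.
\end{proof}

\section{Proof of Theorem \ref{zar}}\label{proofzar}

Set $s=50$, so that $5/4+4/(s+1)<4/3$. The {\em grid} is the graph $K_{3,3}'$, signed so that its six vertices of degree three are lines and its nine vertices of degree two are points. Let $F$ be obtained from the grid by deleting each edge $c\ell$ and adding two hooks with roots $c,\ell$ in its place, using new vertices for everything except the roots. Put $T=|V(F)|$.

\begin{claim}
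$z(n,F)=\Omega(n^{4/3})$.
\end{claim}

\begin{proof}
Let $q$ be a power of $3$. By Lemma \ref{forcing}(b), a signed copy of $F$ in $W(q)$ gives a signed copy of the grid. It is classical that there is none when $q$ is odd, and we recall why.

Let the grid have lines $\ell_1,\ell_2,\ell_3,m_1,m_2,m_3$, and let the vector $p_{ij}$ span $\ell_i\cap m_j$. The lines $\ell_1$ and $\ell_2$ do not meet, since $W(q)$ has girth $8$. So $p_{11},p_{12},p_{21},p_{22}$ is a basis. After rescaling,
\[
\ell_3=\langle p_{11}+p_{21},\,p_{12}+p_{22}\rangle,\qquad
m_3=\langle p_{11}+p_{12},\,p_{21}+\gamma p_{22}\rangle,
\]
and $\gamma=1$ because these lines meet. Since $\omega$ vanishes on all six lines,
\[
\omega(p_{11},p_{22})+\omega(p_{21},p_{12})=0=\omega(p_{11},p_{22})+\omega(p_{12},p_{21}).
\]
Adding gives $\omega(p_{11},p_{22})=0$. Then $p_{11}$ is orthogonal to a basis, a contradiction.
\end{proof}

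For the upper bound, suppose that $\limsup\log_n\ex(n,F)\ge4/3$. We will show that few pairs of points are linked, and that this traps many $8$-cycles on a small set of points, contrary to Lemma \ref{key}.

We use the regularization theorem of Erd\H{o}s and Simonovits \cite{ES}: for fixed $0<\alpha<1$, an $n$-vertex graph with at least $n^{1+\alpha}$ edges has a subgraph with $m$ vertices and $\Omega(m^{1+\alpha})$ edges whose degrees are within a factor $O_\alpha(1)$ of each other, where $m\to\infty$ with $n$. Apply it to bipartite $F$-free graphs with $\alpha$ tending slowly to $1/3$, and delete edges at random if the degrees are too large. We obtain a sequence of bipartite $F$-free graphs with $d^3$ vertices and all degrees $d^{1+o(1)}$, where $d\to\infty$.

Each of these graphs can be signed in two ways. Delete every edge which fails to be $T$-hooked under at least one of the two. By Lemma \ref{hooked} this removes an $o(1)$ proportion of the edges. What is left is $K_{3,3}'$-free. Indeed, a copy of $K_{3,3}'$ is a grid under one of the signings, and choosing hooks greedily would give a copy of $F$ in the original graph. Now repeatedly delete vertices whose degree is below a quarter of the present average degree, keeping this threshold fixed. We obtain $F$-free graphs $G$ satisfying \eqref{host}. Sign $G$ in either way, with points $\cP$ and lines $\cL$. From now on, {\em linked} means $(T+1)$-linked in $G$.

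\begin{claim}\label{fewlinked}
There are at most $d^{5+o(1)}$ linked pairs.
\end{claim}

\begin{proof}
The $T$-hooked pairs of $G$ form a signed graph $G^*$ on $(\cP,\cL)$. It has no signed copy of the grid, as $G$ is $F$-free. So among any six lines, some two have at most eight common neighbours in $G^*$. By Tur\'an's theorem, the neighbourhood of a point of degree $x\ge10$ in $G^*$ contains at least $x^2/20$ such pairs. The squares of the degrees of the points therefore sum to at most $d^{6+o(1)}$, and $|E(G^*)|\le d^{9/2+o(1)}$.

If a line $\ell$ has more than $T$ neighbours linked to $c$, then $c,\ell$ is $T$-hooked: given $Z$, choose such a neighbour outside $Z$ and a link avoiding $Z\cup\{\ell\}$. So the number of triples $(c,a,\ell)$ with $c,a$ linked and $a\ell\in E(G)$ is at most
\[
T|\cP||\cL|+d^{1+o(1)}|E(G^*)|\le d^{6+o(1)}.
\]
Each linked pair is in $d^{1+o(1)}$ such triples.
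\end{proof}

Call a point {\em popular} if it is linked to more than $d^{2.1}$ points. For a pair $P$ of points, let $S(P)$ be the set of points which are linked to both members of $P$ and are not popular. By Claim \ref{fewlinked} there are at most $d^{2.9+o(1)}$ popular points, and $\sum_P|S(P)|\le d^{7.1+o(1)}$. So at most $d^{5.9+o(1)}$ pairs have $|S(P)|>d^{1.2}$.

Take the family of cycles from Lemma \ref{cycles}, with $a\in\cP$. It has $h(u_1)=h(u_2)=3$ and $h(a,b)=6$. Hence we lose an $o(1)$ proportion by discarding the cycles in which $u_1$ or $u_2$ is popular or $|S(a,b)|>d^{1.2}$. By Lemma \ref{regular}(a,b), the rest contain a regular family $X$ with the same dimension function $h$. Put $k=2s+1=101$.

\begin{claim}\label{trapped}
There are a set $S$ of at most $d^{1.2}$ points and a nonempty family $X'\subseteq X$ such that $u_1,u_2\in S$ in every member of $X'$, and every value of $(a,b)$ or of $(u_1,u_2)$ which occurs in $X'$ occurs at least $d^{2-6/k-o(1)}$ times.
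\end{claim}

\begin{proof}
As in Lemma \ref{necklace}, view $X$ as a bipartite multigraph $\Gamma$. A cycle is an edge of weight one from $(a,b)$ on the left to $(u_1,u_2)$ on the right, labelled by its four lines, and a vertex is labelled by its two points. There are $N=d^{6+o(1)}$ vertices, all of degree $d^{2+o(1)}$. Lemma \ref{walks} applies with $\beta=d^{-2/3+o(1)}$. So a random closed walk $x_0,f_1,x_1,\dots$ of length $2k$ starting on the left is improper with probability $o(1)$. Since $k$ is odd, $x_k$ is on the right.

Condition on $x_0$ and $x_k$, and suppose that some point of $x_0$ is not linked to some point of $x_k$. Every proper walk of length $k$ from $x_0$ to $x_k$ contains a link between these two points. So there is a set $Z$ of at most $T+1$ vertices which meets the labels strictly between the ends of every such walk. Assign to each proper walk one such element of $Z$, and assign one further symbol to all improper walks. The two halves of the closed walk receive the same symbol with probability at least $1/(T+2)$, and then the closed walk is improper. It follows that, with probability $1-o(1)$, both points of $x_k$ are linked to both points of $x_0$. They are not popular, so they lie in $S(x_0)$.

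For a left vertex $x$, let $\Pi_x$ be the coordinate projection onto the right vertices with both points in $S(x)$, and let $e_x$ be the unit vector at $x$. Half of the weight of the closed walks starts on the left. By the previous paragraph and \eqref{holder},
\[
\sum_{x\text{ left}}\|\Pi_xM^ke_x\|^2\ge\tfrac14\tr M^{2k}
\ge\tfrac14N^{-1/k}\sum_{x\text{ left}}\|M^{k-1}e_x\|^2 .
\]
So for some $x$ the operator norm of $\Pi_xM$ is at least $\frac12N^{-1/(2k)}$. Put $S=S(x)$, and let $\Gamma'$ consist of the edges of $\Gamma$ with $u_1,u_2\in S$. Its biadjacency matrix, with multiplicities, has norm at least $d^{2-3/k-o(1)}$.

Let $\delta$ be the largest minimum degree of a nonempty subgraph of $\Gamma'$. Delete vertices of degree at most $\delta$ one at a time, and split the edges according to the side of the end deleted first. This writes the biadjacency matrix as a sum of two nonnegative matrices, one with row sums at most $\delta$ and one with column sums at most $\delta$. The squared norm of a nonnegative matrix is at most its largest row sum times its largest column sum. Thus
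\[
d^{2-3/k-o(1)}\le2\sqrt{\delta\, d^{2+o(1)}},
\]
and $\delta\ge d^{2-6/k-o(1)}$. Let $X'$ be the edge set of a subgraph of minimum degree $\delta$.
\end{proof}

Apply Lemma \ref{regular}(a) to $X'$, and let $h'$ be the resulting dimension function. Let $I$ be the set of all eight coordinates, and let $P$ be either $\{a,b\}$ or $\{u_1,u_2\}$. By Claim \ref{trapped}, $h'(I\mid P)\ge2-6/k$, while $h(I\mid P)=2$. By Lemma \ref{regular}(b), every coordinate $v$ satisfies
\[
h'(v\mid P)=h'(I\mid P)-h'(I\mid P,v)\ge 2-\tfrac6k-h(I\mid P,v)=h(v\mid P)-\tfrac6k .
\]
In particular, $h'(\ell_1\mid a,b)$ and $h'(m_1\mid a,b)$ are positive, and
\[
h'(u_1\mid a,b)\ge1-\tfrac6k,\qquad h'(a,b)\ge h'(a\mid u_1,u_2)\ge1-\tfrac6k .
\]
On the other hand $h'(u_1)\le1.2$, because $u_1\in S$. Lemma \ref{key}, applied to the walks $a\ell_1u_1m_1b$, now gives
\[
3.7<4-\frac{24}{101}\le h'(a,b)+3h'(u_1\mid a,b)\le3h'(u_1)\le3.6 .
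\]
This contradiction shows that $\limsup\log_n\ex(n,F)<4/3$, and completes the proof of Theorem \ref{zar}.

\section{Conclusion}

We have shown that the Tur\'an exponent of a bipartite graph can be strictly larger than its Berge exponent in all large uniformities, and that it can be strictly smaller than its Zarankiewicz exponent. Theorem \ref{zar} also settles the vertex gluing problem of Dong, Gao and Liu \cite{DGL}. Identify a point in one copy of its graph $F$ with a line in another copy. The resulting graph does not occur in $W(q)$ for odd $q$. So gluing two graphs with Tur\'an number $O(n^{4/3-\eps})$ at one vertex can give Tur\'an number $\Omega(n^{4/3})$.

Several questions remain. First, we have not determined the dependence on $r$ for a single theta graph. For $C_4$, the order $n^{3/2}$ is attained for $r\le6$ in \cite{GMT}, and the range $r\ge7$ is raised there and in \cite{HT}. The same blow-up reaches $r\le9$ if one starts from a $3$-partite subhypergraph of the $3$-uniform hypergraphs of girth five with $\Omega(n^{3/2})$ hyperedges found by Lazebnik and Verstra\"ete \cite{LV}. Replace each vertex by at most three copies, using the same number throughout each part. A Berge-$C_4$ cannot lie among the copies of one vertex, so it would give a Berge cycle of length at most four in the original hypergraph. We do not know the order of $\ex_r(n,C_4^B)$ for $r\ge10$.

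Second, is there a bipartite graph $F$ containing a cycle for which $\ex_r(n,F^B)=\Theta(\ex(n,F))$ for all large $r$? Finally, our proof of Theorem \ref{zar} gives no explicit $\eps$, and it would be interesting to know how large the gaps in Theorems \ref{berge} and \ref{zar} can be.

\end{document}
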